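\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\Ar}{\mathcal A_{\mathbf r}}
\newcommand{\E}{\mathcal E}
\newcommand{\bs}{\mathbf s}
\newcommand{\dl}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\tin}{t_{\mathrm{in}}}
\newcommand{\tout}{t_{\mathrm{out}}}
\newcommand{\len}{\operatorname{len}_{\dl}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Fermi acceleration in the restricted problem]{Fermi acceleration and final motions in the planar restricted $(N+1)$-body problem}
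\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A massless body attracted by moving primaries does not conserve its energy. We show that there is no limit to the energy it can gain or lose, as soon as the braid of the primaries keeps growing modulo full twists. This condition holds for the Figure-Eight solution and, for any three masses, on a set of positive measure of quasi-periodic motions.

Under this condition every incoming velocity is joined to every outgoing velocity, and for almost every pair the orbit is collision-free. With binary collisions regularized, there are also orbits whose mean speed tends to infinity, and such motions can be combined in the past and the future with hyperbolic, parabolic, bounded and oscillatory ones. No small parameter and no genericity assumption is used.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec;intro}

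Let $q_1(t),\dots,q_N(t)\in\rr^2$ be a solution of the Newtonian $N$-body problem with positive masses $m_1,\dots,m_N$, called the primaries, and put $m=\sum_i m_i$. In the planar restricted $(N+1)$-body problem a further body of zero mass moves according to
\begin{equation}\label{eq;R}
\ddot x=\nabla U(x,t),\qquad U(x,t)=\sum_{i=1}^N\frac{m_i}{|x-q_i(t)|}.
\end{equation}
We assume once and for all that the primaries stay bounded and stay apart:
\begin{equation}\label{eq;bdd}
r_0:=\sup_{i,\,t\in\rr}|q_i(t)|<\infty,\qquad \inf_{i\ne j,\,t\in\rr}|q_i(t)-q_j(t)|>0 .
\end{equation}
By conservation of their energy, their velocities are then bounded. A \emph{regularized solution} is a solution of \eqref{eq;R} which is continued through its collisions with the primaries by the method of Levi-Civita \cite{LC20}; the equations are recalled in \eqref{eq;LC}.

Chazy \cite{Ch22} divided the motions into four classes as $t\to+\infty$, and likewise as $t\to-\infty$. We use the first two in a sharpened form which records a unit vector $\bs$. Put $\rho_h(t)=\sqrt{2h}\,t$ for $h>0$, and $\rho_0(t)=(9m/2)^{1/3}t^{2/3}$.
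\begin{itemize}
\item \textbf{hyperbolic}: $x(t)=\rho_h(|t|)\bs+O(\sqrt{|t|})$ with $h>0$;
\item \textbf{parabolic}: $x(t)=\rho_h(|t|)\bs+O(\sqrt{|t|})$ with $h=0$;
\item \textbf{bounded}: $\limsup|x(t)|<\infty$;
\item \textbf{oscillatory}: $\liminf|x(t)|<\limsup|x(t)|=\infty$.
\end{itemize}
In the first two cases we say that $x$ \emph{escapes with energy $h$ in the direction $\bs$}. Then $\ddot x$ is integrable at infinity, so $\dot x(t)\to\pm\sqrt{2h}\,\bs$ as $t\to\pm\infty$.

Oscillatory motions go back to Sitnikov \cite{Si60}. For two primaries see \cite{LS80,GMS16,GMSS17}, and \cite{PT22} for a variational construction. For three or more, the results we know are perturbative and concern special primaries: central configurations in \cite{AGPY18}, and suitable periodic orbits in \cite{SZ20}. Orbits which escape in one time direction, and symmetric ones which escape in both, were constructed by Chen and Yu \cite{CY26}. Yu then proved the following.

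\begin{thm}[\cite{Yu}]\label{thm;Yu}
If the primaries move periodically, then for all $h\ge0$ and all unit vectors $\bs^\pm$ some regularized solution escapes with energy $h$ in the direction $\bs^\pm$ as $t\to\pm\infty$.
\end{thm}

Here the energy is the same at both ends. But \eqref{eq;R} does not conserve energy: a body swinging around a moving primary may leave faster than it came. Whether repeated encounters of this kind can produce unlimited energy is the problem of Fermi acceleration \cite{Fe49}. For the use of gravitating systems as accelerators see Dyson \cite{Dy63}.

For smooth time-dependent Hamiltonians, unbounded energy growth was obtained by Mather and in \cite{BT99,DLS00,GT08}. These constructions start at high energy and need a non-degeneracy condition. In celestial mechanics, drift of the Jacobi constant or of other actions has been proved in perturbative regimes, for instance in \cite{Bo06,Xu14,DKRS19}; along those orbits the energy stays in a bounded range away from the primaries. We know of no earlier answer to the following question for any motion of the primaries satisfying \eqref{eq;bdd}.

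\textbf{Question.} \emph{Can a body arriving with a given velocity, possibly zero, leave with any velocity whatever? Can it remain in the system and be accelerated without bound?}

The first part is the counterpart, for the restricted problem, of Montgomery's question on the image of a scattered beam \cite{Mo25}; see \cite{DMMY20,LY26} for the unrestricted problem. To make the second part precise, let $\len(x;s,t)$ be the integral of $|\dot x|$ over those times in $[s,t]$ at which $x$ is at distance at least $\dl$ from every primary.

\begin{dfn}
A regularized solution is \textbf{accelerating} as $t\to+\infty$ if $\liminf|x(t)|<\infty$ and $\len(x;0,t)/t\to\infty$ for some $\dl>0$. The definition for $t\to-\infty$ is symmetric.
\end{dfn}

The energy $\frac12|\dot x|^2-U$ of such a solution is unbounded, even if times near collisions are disregarded.

Our hypothesis is topological. By \eqref{eq;bdd} there are $\dl>0$ and unit vectors $e(t)$ such that the $N$ lines $q_i(t)+\rr e(t)$ are at mutual distance at least $4\dl$. We fix them from now on. For $s<t$, complete $q|_{[s,t]}$ to a braid as follows. At each end, rotate the configuration until $e$ points upwards, and slide the points linearly to $(1,0),\dots,(N,0)$, keeping the order of their abscissas. Let $\beta(s,t)$ be the class of this braid in $B_N/Z$, where $B_N$ is the braid group and $Z$ is generated by the full twist.

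\begin{dfn}\label{dfn;braiding}
The primaries are \emph{braiding} if, for every finite set $F\subset B_N/Z$, we have $\beta(s,t)\notin F$ whenever $t-s$ is large enough.
\end{dfn}

Another choice of $e(t)$ changes $\beta(s,t)$ by boundedly many generators, so it does not affect the definition. Note that braiding forces $N\ge3$.

\begin{rem}
The primaries are braiding in each of the following cases.

(a) They are periodic, and the pure braid of one period is not a power of the full twist. Indeed, the pure braid group modulo $Z$ is torsion-free. An example is the Figure-Eight \cite{CM00}, whose braid is $(\sigma_1\sigma_2^{-1})^3$.

(b) For two pairs of primaries, $\arg(q_i-q_j)-\arg(q_k-q_l)=\omega t+O(1)$ with $\omega\ne0$. Indeed, the increment of this difference is unaffected by full twists, so it is bounded when $\beta(s,t)$ ranges over a finite set. This covers quasi-periodic planetary and hierarchical systems with two different mean motions. By KAM theory \cite{Ar63,Fj02}, for any three masses such motions fill a set of positive measure.
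\end{rem}

\begin{thm}\label{thm;scatter}
Let the primaries be braiding. For all $h^-,h^+\ge0$ and all unit vectors $\bs^-,\bs^+$, some regularized solution escapes with energy $h^\pm$ in the direction $\bs^\pm$ as $t\to\pm\infty$. In particular, any $v^-,v^+\in\rr^2$ are the limits of $\dot x$ at $-\infty$ and $+\infty$ along a regularized solution. For almost every $(v^-,v^+)\in\rr^4$ this solution is collision-free.
\end{thm}

\begin{thm}\label{thm;final}
Let the primaries be braiding. Choose a past and a future independently from the following list: escape with any given energy $h\ge0$ in any given direction; bounded; oscillatory; accelerating. Then some regularized solution has this past and this future.
\end{thm}

For example, a comet falling parabolically from any direction can be captured by the Figure-Eight and accelerated forever.

\begin{rem}
Some hypothesis is needed for such energy growth. If the primaries rotate rigidly, the Jacobi integral bounds the speed of each orbit in any bounded region away from them. We do not claim that braiding is necessary. We also obtain no rate of acceleration, and we do not exclude regularized collisions in Theorem \ref{thm;final}.
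\end{rem}

The proof develops the method of \cite{Yu}. There the action
$$\A(x;s,t)=\int_s^t\tfrac12|\dot x|^2+U(x,u)\,du$$
is renormalized at infinity, and coercivity in space is forced by tying the path to two primaries. The remaining freedom, translation by a period, costs nothing and is removed by a normalization of time. If $h^+\ne h^-$, however, a translation changes the renormalized action by a multiple of $h^+-h^-$, and the functional is unbounded below.

Our main point is that a tie can also force coercivity \emph{in time}. We tie the path to all the primaries by a loop which is short at a chosen date. At distant dates the braid has stretched this loop, and following it is expensive. A long sequence of such ties holds the minimizer near the chosen dates against any difference of energies. It plays the role of the barriers in Mather's variational method \cite{Ma93}, but its strength comes from topology and needs no non-degeneracy. The normalization of time, and the time variation relative to a primary in Section \ref{sec;reg}, are taken from \cite{Yu}. The stretching of curves by a braid is familiar from the theory of fluid stirring \cite{BAS00}.

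Finally, we borrow a device from the $N$-center problem. As in Bolotin \cite{Bo84} and Klein and Knauf \cite{KK92}, we work on a cover of the plane with branching of order two at the primaries. On it a minimizer can have only regularizable collisions, whatever its homotopy class.

\section{Minimizers tied with the braid of the primaries}\label{sec;tied}

From now on the primaries are braiding. The letter $C$ denotes positive constants whose value may change, and $C(M)$ denotes such constants depending on $M$.

Put $R=2r_0+2\dl$. Let $\chi$ be a smooth function equal to $1$ on $[0,\dl]$ and to $0$ on $[2\dl,\infty)$. Let $f_t$ be the flow, from time $0$ to time $t$, of the vector field $\sum_i\chi(|x-q_i(t)|)\dot q_i(t)$. It translates the $\dl$-disc about $q_i(0)$ to the $\dl$-disc about $q_i(t)$, and it is the identity for $|x|\ge R$. The map $f_tf_s^{-1}$ is $e^{C|t-s|}$-Lipschitz.

Let $\HH$ be the hyperbolic plane, and let $G\cong\zz_2*\dots*\zz_2$ be generated by the half-turns $a_1,\dots,a_N$ about the midpoints of the sides of a regular ideal $N$-gon. The quotient $\HH/G$ is a plane with $N$ cone points. We identify it with $\rr^2$ so that the cone points are the $q_i(0)$. Let $\pi:\HH\to\rr^2$ be the projection and put $\pi_t=f_t\circ\pi$. Thus $\pi_t$ is a covering with branching of order two over the $q_i(t)$.

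Let $d_t$ be the length metric on $\HH$ pulled back by $\pi_t$ from the Euclidean metric. It is proper, and $d_t\le e^{C|t-s|}d_s$. The parabolic points of $G$ on the circle $\partial\HH$ are called \emph{cusps}. The components of $\pi_t^{-1}\{|x|>R\}$ do not depend on $t$. There is one for each cusp $c$, and we denote it by $O_c$.

A \emph{lifted path} is a continuous map $z:[s,t]\to\HH$ whose projection $x(u)=\pi_u(z(u))$ is of class $H^1$. Collisions are allowed. We write $\A(z;s,t)$ for $\A(x;s,t)$. Since $\pi_s(z(u))=f_sf_u^{-1}(x(u))$,
\begin{equation}\label{eq;frozen}
\Big|\frac{d}{du}\pi_s(z(u))\Big|\le Ce^{C|u-s|}\big(1+|\dot x(u)|\big).
\end{equation}

\begin{lem}\label{lem;low}
If $\A(z;s,t)\le M$ and $|x(u)|\le2R$ for some $u\in[s,t]$, then $t-s$, $\max|x|$ and the $d_s$-length of $z$ are at most $C(M)$.
\end{lem}

\begin{proof}
We have $U\ge m/(|x|+r_0)$, so the Lagrangian is at least $|\dot x|\sqrt{2m/(|x|+r_0)}$. This bounds $\max|x|$. The lower bound for $U$ then bounds $t-s$. Finally use \eqref{eq;frozen} and the Cauchy--Schwarz inequality.
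\end{proof}

\begin{lem}\label{lem;join}
If $0<t-s\le\ell$ and $d_s(w,w')\le\ell$, there is a lifted path from $w$ at time $s$ to $w'$ at time $t$ with action at most $C(\ell)/(t-s)$.
\end{lem}

\begin{proof}
The lifts of the $\dl$-discs about the primaries are at mutual distance at least $2\dl$, and their boundaries have length $4\pi\dl$. Taking detours along these boundaries, we can join $w$ to $w'$ by a curve of $d_s$-length at most $C(\ell)$ which avoids the open discs, apart from a radial segment at each end. Give each of the three pieces a third of the time. Traverse the middle piece at constant speed. On a radial segment whose inner end is at distance $r$ from the primary, let the distance be $r+(\dl-r)\theta^{2/3}$, with $\theta\in[0,1]$ affine in time. The kinetic and potential integrals are then at most $C(\ell)/(t-s)$ and $C(t-s)$.
\end{proof}

\begin{lem}\label{lem;reg}
Let $z:\rr\to\HH$ be a lifted path, with locally finite action. Suppose that every time is interior to an interval on which $z$ minimizes $\A$ among lifted paths with the same endpoints. Then $x$ is a regularized solution.
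\end{lem}

The proof is given in Section \ref{sec;reg}.

We now describe the ties. The components of the preimages under $\pi_t$ of the rays $q_i(t)+[0,\infty)e(t)$ are the \emph{edges} at time $t$, and $\E_t$ is the set of them. They cut $\HH$ into \emph{tiles}. This tessellation is the image of the tessellation by regular ideal $N$-gons under a lifted homeomorphism of the plane. Such a lift normalizes $G$ and extends to a homeomorphism of $\partial\HH$. So the combinatorial structure does not depend on $t$.

A \emph{chord} is a pair of distinct cusps. Two chords are \emph{linked} if they have four distinct ends which alternate on the circle. An \emph{arc at time $t$} is either of the two open arcs of $\partial\HH$ bounded by the ends of an edge of $\E_t$. We use the following standard facts.

\begin{enumerate}
\item[(E1)] Each edge contains one branch point, joins two distinct cusps, and meets $O_c$ only if it ends at $c$. We identify it with its chord. No two edges of $\E_t$ are linked. They form $N$ orbits of $G$, with stabilizers of order two.
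\item[(E2)] Each tile has $N$ cusps as vertices and one side over each ray. The group $G$ permutes the tiles simply transitively, and the dual graph is a tree. The part of a closed tile over $\{|x|\le2R\}$ has $d_t$-diameter at most $C$, since it is a disc with parallel slits.
\item[(E3)] Put a cusp $c$ at $\infty$ in the upper half-plane, so that its stabilizer is generated by $w\mapsto w+1$. The edges of $\E_t$ ending at $c$ have their other ends at an increasing sequence $(w_k)_{k\in\zz}$ with $w_{k+N}=w_k+1$. Any other edge has ends $a<b$ with $b-a\le1$, because it is not linked with its translate.
\item[(E4)] Every nonempty open subset of $\partial\HH$ contains the closure of an arc at time $t$.
\end{enumerate}

Let $\iota_t(a,b)$ be the number of edges of $\E_t$ linked with the chord $\{a,b\}$, and put $\iota_t(a,a)=0$. A curve from $O_a$ to $O_b$ crosses all these edges. Two consecutive ones are sides of one tile, so they lie over different rays. Between them the projection of the curve crosses a strip of width $2\dl$ at distance at least $\dl$ from all primaries. Hence
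\begin{equation}\label{eq;cross}
\iota_t(a,b)\le1+\ell/(2\dl),
\end{equation}
where $\ell$ is the $d_t$-length of the part of the curve outside the open $\dl$-discs.

For a lifted path $z$ and each time $u$, choose a cusp $c(u)$ with $d_u(z(u),O_{c(u)})\le R$, and with $z(u)\in O_{c(u)}$ if $|x(u)|>R$. Extend $z|_{[s,t]}$ at its two ends to $O_{c(s)}$ and $O_{c(t)}$. Then \eqref{eq;frozen} and \eqref{eq;cross} give
\begin{equation}\label{eq;iota}
\iota_s(c(s),c(t))\le Ce^{C(t-s)}\big(1+\len(x;s,t)\big).
\end{equation}

Let $J^-,J^+$ be arcs with disjoint closures. We say that a chord \emph{splits} $(J^-,J^+)$ if it has one end in each of the two components of $\partial\HH\setminus(\overline{J^-}\cup\overline{J^+})$. It is then linked with every chord from $J^-$ to $J^+$. The next proposition is the only place where braiding is used, and it is proved in Section \ref{sec;gate}.

\begin{prop}\label{prop;gate}
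There are an integer $n_0$ and a function $\Phi:[0,\infty)\to[1,\infty)$ tending to infinity with the following property. For every $T$ and every arc $J^-$ at time $T$, there is an arc $J^+$ at time $T$ such that
\begin{enumerate}
\item[(a)] the closures of $J^-$ and $J^+$ are disjoint, and their edges are at most $n_0$ tiles apart;
\item[(b)] for every $u\in\rr$, at least $\Phi(|u-T|)$ edges of $\E_u$ split $(J^-,J^+)$.
\end{enumerate}
\end{prop}

\begin{dfn}
A pair $(J^-,J^+)$ of arcs at time $T$ satisfying (a) and (b) is a \emph{gate of date $T$}.
\end{dfn}

This notion is symmetric in the two arcs. A gate can be passed cheaply only near its date, in the following sense.

\begin{lem}\label{lem;pin}
For every $M$ there is $D(M)\ge1$ with the following property. Let $(J^-,J^+)$ be a gate of date $T$, and let $w$ be the branch point on the edge of $J^-$. Suppose that $c(s)\in J^-$, $c(t)\in J^+$ and $\A(z;s,t)\le M$. Then $|x|\le R$ somewhere on $[s,t]$, and
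$$|u-T|\le D(M),\qquad d_T(z(u),w)\le D(M)\qquad\text{for all }u\in[s,t].$$
\end{lem}

\begin{proof}
If $|x|>R$ on $[s,t]$, then $c(s)=c(t)$, which is impossible. So Lemma \ref{lem;low} applies, and \eqref{eq;iota} gives
$$\Phi(|s-T|)\le\iota_s(c(s),c(t))\le C(M).$$
This bounds $|u-T|$ on $[s,t]$. The extension of $z$ to a curve from $O_{c(s)}$ to $O_{c(t)}$ therefore has bounded $d_T$-length, and it has bounded projection. It meets the edge of $J^-$, which separates these two sets. A point of that edge with bounded projection is at bounded distance from $w$.
\end{proof}

Gates with arbitrary dates can be put in series at bounded cost.

\begin{lem}\label{lem;next}
There is $\ell_0$ with the following property. Let $J$ be an arc at any time, $c\in J$ a cusp, $w\in O_c$ a point with $|\pi(w)|=2R$, and $T\in\rr$. Then there are a gate $(J^-,J^+)$ of date $T$, a cusp $c'\in J^+$, and a point $w'\in O_{c'}$ over any prescribed point of the circle $|x|=2R$, such that
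$$c\in J^-,\qquad J\cup J^-=\partial\HH .$$
Moreover $w'$ and the branch points on the two edges of the gate are within $d_T$-distance $\ell_0$ of $w$.
\end{lem}

\begin{proof}
Use the coordinates of (E3) for $c$. The complement of $J$ is an interval $[a,b]$ of length at most $1$. The tiles at time $T$ with vertex $c$ form a row, and the $k$-th has its other vertices in $[w_k,w_{k+1}]$. At most $N+2$ of these intervals meet $[a,b]$. The point $w$ lies in a closed tile of the row, so within $N+2$ steps we reach a tile whose interval misses $[a,b]$.

As $N\ge3$, this tile has a side which does not end at $c$. Let $J^-$ be the arc containing $c$ bounded by this side, and take $J^+$ from Proposition \ref{prop;gate}. The tile just beyond the edge of $J^+$ has a vertex $c'\in J^+$, and it contains a point of $O_{c'}$ over the circle $|x|=2R$. Moving along this circle by less than one turn gives $w'$. Only boundedly many tiles were crossed, so (E2) bounds the distances.
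\end{proof}

\section{Proof of Theorems \ref{thm;scatter} and \ref{thm;final}}\label{sec;main}

Fix a past and a future from the list in Theorem \ref{thm;final}. At an escaping end let $h^\pm,\bs^\pm$ be the prescribed data, and at any other end put $h^\pm=0$. Let $H=h^-+h^+$. Constants may now depend on $h^\pm$.

\subsection{The reference path}
We arrange gates in \emph{trains} indexed by integers $n$. Train $0$ is always present. The trains $n>0$ are present if the future is not escaping, and the trains $n<0$ if the past is not escaping. Train $n$ has $K_n$ gates, with dates
$$S_n,\ S_n+\tau_n,\ \dots,\ S_n+(K_n-1)\tau_n ,$$
and it ends at time $S_n+K_n\tau_n$. A pause of length $P_n$ separates it from train $n+1$. We take $S_0=0$ and $\tau_0=1$. On a side which is not escaping we take
\begin{itemize}
\item $\tau_n=1$ and $P_n=1$ in the bounded case;
\item $\tau_n=1$ and $P_n=1+|n|$ in the oscillatory case;
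\item $\tau_n\in\{1,\frac12,\frac13,\dots\}$ decreasing to $0$ with $|n|$, and $P_n=1$, in the accelerating case.
\end{itemize}
The $K_n$ will be chosen below. Quantities attached to an absent train or pause are taken to be $0$.

Number all dates consecutively as $T_j$, with $T_0=0$. Start from a point $w_0$ with $|\pi(w_0)|=2R$ and any arc containing its cusp. Apply Lemma \ref{lem;next} repeatedly, forwards for $j\ge0$, and backwards with the two arcs exchanged for $j<0$. We obtain gates $(J_j^-,J_j^+)$ of date $T_j$ and points $w_j\in O_{c_j}$ over the circle $|x|=2R$, with
\begin{equation}\label{eq;nest}
c_j\in J_j^-,\qquad c_{j+1}\in J_j^+,\qquad J_j^+\cup J_{j+1}^-=\partial\HH .
\end{equation}
The point $w_{j+1}$ and the branch point on the edge of $J_j^-$ are within $d_{T_j}$-distance $2\ell_0$ of $w_j$. If the past is escaping we take $\pi(w_0)=2R\bs^-$. If the future is escaping we take $\pi(w_{K_0})=2R\bs^+$.

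By \eqref{eq;nest}, the arcs $J_j^-$ increase and the arcs $J_j^+$ decrease with $j$. A chord which splits gate $j$ has both ends in $J_{j+1}^-$, so it splits no later gate.

Put
$$p_\pm(r)=\Big(2h^\pm+\frac{2m}{r+r_0}\Big)^{1/2}.$$
The \emph{reference path} $\bar z:\rr\to\HH$, with projection $\bar x$, is defined as follows.
\begin{itemize}
\item For gate $j$ in train $n$, it goes from $w_j$ to $w_{j+1}$ during $[T_j,T_j+\tau_n]$, with action at most $C_0/\tau_n$ (Lemma \ref{lem;join}).
\item During a pause $[a,b]$ it moves radially, with $|\bar x(t)|=2R+\min(t-a,b-t)^{2/3}$. Enlarging $C_0$, the action is at most $C_0(b-a)^{1/3}$.
\item At an escaping end it moves radially, with $\dot r=p_+(r)$ for $t\ge K_0$, respectively $\dot r=-p_-(r)$ for $t\le0$, where $r=|\bar x|$.
\end{itemize}
Outside the trains, its action on any interval of length at most one is bounded by a constant. Since $0\le U-m/(r+r_0)\le Cr^{-2}$ for $r\ge2R$, and $p_\pm(r)\ge r^{-1/2}/C$, on each escaping tail we have
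\begin{equation}\label{eq;C1}
\int\Big(U(\bar x,t)-\frac{m}{|\bar x|+r_0}\Big)dt\le C_1 .
\end{equation}

Set
$$M_n=C_0/\tau_n+3H+1,\qquad D_n=D(M_n)+2\ell_0 .$$
We require
\begin{equation}\label{eq;K1}
K_n\tau_n\ge D_{n-1}+D_n+D_{n+1}+4 .
\end{equation}
Then, for gate $j$ in train $n$, the interval $|t-T_j|\le D_n+1$ meets no trains other than $n-1,n,n+1$. Apply Lemma \ref{lem;low} to $\bar z$ on this interval, and then Lemma \ref{lem;join}. We get a constant $\Psi_n$, depending on $\tau_{n-1},\tau_n,\tau_{n+1}$ but not on the lengths of the trains or pauses, with the following property.

\begin{enumerate}
\item[(S)] If $|u-T_j|\le D_n$ and $d_{T_j}(w,w_j)\le D_n$, then the point $w$ at time $u$ can be joined to $\bar z$ at time $T_j+D_n+1$, and can be reached from $\bar z$ at time $T_j-D_n-1$, by lifted paths of action at most $\Psi_n$.
\end{enumerate}

Let $K_n$ be the least integer satisfying \eqref{eq;K1} and
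\begin{equation}\label{eq;K2}
K_n>\Psi_{n-1}+\Psi_{n+1}+C_0\big(P_{n-1}^{1/3}+P_n^{1/3}\big)+2C_1 .
\end{equation}
It depends only on $P_{n-1}$, $P_n$ and the $\tau_i$ with $|i-n|\le2$. Thus $K_n$ is bounded in the bounded case, and $K_n=O(|n|^{1/3})$ in the oscillatory case. In the accelerating case we let $\tau_n$ decrease so slowly that $K_n=o(|n|)$.

\subsection{The renormalized action}
Put $\Lambda=2K_0$. For a large integer $k$, let $\Gamma_k$ be the set of lifted paths $z:[t^-,t^+]\to\HH$ satisfying the following conditions.
\begin{itemize}
\item If the future is escaping, $z(t^+)$ is the point of the forward tail of $\bar z$ at radius $k$, and $t^+$ is free. Otherwise $t^+$ is the end of train $k$, and $z(t^+)=\bar z(t^+)$.
\item If the past is escaping, $z(t^-)$ is the point of the backward tail at radius $k$, and $t^-$ is free. Otherwise $t^-=S_{-k}$ and $z(t^-)=\bar z(t^-)$.
\item The time is normalized by
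\begin{equation}\label{eq;norm}
|x(t)|\le2R\quad\text{for some }t\in[-\Lambda,\Lambda]\cap[t^-,t^+].
\end{equation}
\end{itemize}
Let $L_k^\pm=\int_{2R}^kp_\pm(r)\,dr$ at an escaping end, and $L_k^\pm=0$ otherwise. Define
$$\Ar(z)=\A(z;t^-,t^+)+h^+t^+-h^-t^--L_k^+-L_k^- .$$

A restriction of $\bar z$ belongs to $\Gamma_k$. By \eqref{eq;norm} we have $h^+t^+-h^-t^-\ge-H\Lambda$, so a minimizing sequence has bounded action. By Lemma \ref{lem;low} and \eqref{eq;frozen}, its times $t^\pm$ are bounded and its paths are equicontinuous in $(\HH,d_0)$. The conditions defining $\Gamma_k$ are closed under uniform convergence, and the action is weakly lower semicontinuous. Hence $\Ar$ has a minimizer $z_k\in\Gamma_k$.

If the future is escaping, let $\tout$ be the last time with $|x|\le2R$. With $r=|x|$ and $\hat x=x/r$, put
$$Q^+=\int_{\tout}^{t^+}\tfrac12|\dot x-p_+(r)\hat x|^2+\Big(U-\frac m{r+r_0}\Big)\,dt .$$
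Both terms of the integrand are nonnegative, and their sum is $\frac12|\dot x|^2+U+h^+-p_+(r)\dot r$. If the future is not escaping, put $\tout=t^+$ and $Q^+=0$. Define $\tin$ and $Q^-$ symmetrically. Then
\begin{equation}\label{eq;split}
\Ar(z)=Q^--h^-\tin+\A(z;\tin,\tout)+h^+\tout+Q^+ .
\end{equation}
By \eqref{eq;norm}, $\tin\le\Lambda$ and $\tout\ge-\Lambda$. For $\bar z$ we have $Q^\pm\le C_1$ by \eqref{eq;C1}, and $\tin=0$, respectively $\tout=K_0$, at an escaping end.

\subsection{The minimizer keeps to the dates}
In this subsection $z=z_k$, and we consider only the trains with $|n|\le k$. Near its two ends $z$ has its cusp in every $J_j^-$, respectively in every $J_j^+$. So we can define
$$t_j=\inf\{u:c(u)\in J_j^+\},\qquad s_j=\sup\{u\le t_j:c(u)\in J_j^-\}.$$
For $u<t_j$ we have $c(u)\in J_{j+1}^-$ by \eqref{eq;nest}. Also $c(u)$ is constant before $\tin$ and after $\tout$. Hence
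$$\tin\le s_j\le t_j\le s_{j+1}\le t_{j+1}\le\tout .$$

Call gate $j$ in train $n$ \emph{good} if $\A(z;s_j,t_j)<M_n$, and \emph{bad} otherwise. For a good gate, Lemma \ref{lem;pin} applies on intervals $[s,t]\supset[s_j,t_j]$ with ends arbitrarily close to $s_j$ and $t_j$. So there is a \emph{good time} $u\in[s_j,t_j]$ with
\begin{equation}\label{eq;good}
|x(u)|\le R,\qquad|u-T_j|\le D_n,\qquad d_{T_j}(z(u),w_j)\le D_n .
\end{equation}
By \eqref{eq;K1}, a good time of train $0$ satisfies $|u|\le\Lambda-4$.

\begin{prop}\label{prop;track}
Every train contains a good gate.
\end{prop}

\begin{proof}
Suppose not, and let $n_1,\dots,n_2$ be a maximal run of consecutive trains without good gates. If train $0$ has no good gate, take the run containing it. Let $j$ be the last good gate before the run and $j'$ the first one after it, with good times $u$ and $u'$.

We build a competitor. It follows $z$ until time $u$, passes to $\bar z$ by (S), follows $\bar z$, and returns by (S) to $z$ at time $u'$. If $j$ or $j'$ does not exist, it follows $\bar z$ all the way to the corresponding endpoint. By \eqref{eq;K1} the times fit together. If the run contains train $0$, the competitor follows $\bar z$ through a date of that train, so it satisfies \eqref{eq;norm}. Otherwise it retains a good time of train $0$. In both cases it belongs to $\Gamma_k$.

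Compare the two paths using \eqref{eq;split}. Every gate between $j$ and $j'$ is bad. If it lies in train $n$, then $z$ spends at least $M_n$ on it, on intervals which do not overlap, while $\bar z$ spends at most $C_0/\tau_n$. So we save at least $(3H+1)\sum_{n=n_1}^{n_2}K_n$. The two junctions and the pauses cost at most
$$\Psi_{n_1-1}+\Psi_{n_2+1}+C_0\sum_{n=n_1-1}^{n_2}P_n^{1/3}.$$
The terms $Q^--h^-\tin$ and $h^+\tout+Q^+$ change only if the run reaches an escaping end, in which case it contains train $0$. Their total increase is then at most
$$H\Lambda+h^+K_0+2C_1\le3HK_0+2C_1 .$$
By \eqref{eq;K2} the saving exceeds the sum of these costs. This contradicts the minimality of $z$.
\end{proof}

Choose a good time $u_n$ in each train. Make the same replacement between $u_{n-1}$ and $u_{n+1}$. It preserves \eqref{eq;norm}, through $\bar z$ if $n=0$ and through $u_0$ otherwise. Minimality gives
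\begin{equation}\label{eq;B}
\begin{split}
\A(z;u_{n-1},u_{n+1})\le\mathcal B_n:={}&\Psi_{n-1}+\Psi_{n+1}\\
&+C_0\Big(\sum_{|i-n|\le1}\frac{K_i}{\tau_i}+P_{n-1}^{1/3}+P_n^{1/3}\Big).
\end{split}
\end{equation}

If the future is escaping, replace $z$ after $u_0$ by a junction (S) followed by $\bar z$. For large $k$ this gives
$$\A(z;u_0,\tout)+h^+\tout+Q^+\le\Psi_0+C_0K_0+h^+K_0+C_1 .$$
Hence $\A(z;u_0,\tout)$ and $Q^+$ are bounded independently of $k$. By Lemma \ref{lem;low}, so is $\tout$.

On $[\tout,t^+]$ put $y=\dot x-p_+(r)\hat x$, so that $\|y\|_{L^2}\le C$. Let $\varrho$ solve $\dot\varrho=p_+(\varrho)$ with $\varrho(\tout)=2R$. Then $\varrho(t)=\rho_{h^+}(t)+O(\log t)$. Since $p_+$ is decreasing, $\frac d{dt}|r-\varrho|\le|y|$. Therefore $r=\rho_{h^+}(t)+O(\sqrt t)$, uniformly in $k$, and in particular $t^+\to\infty$ as $k\to\infty$. Moreover $|\frac d{dt}\hat x|\le|y|/r$ and $\hat x(t^+)=\bs^+$. For large $t$ this gives
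$$|\hat x(t)-\bs^+|\le C\Big(\int_t^\infty\rho_{h^+}(u)^{-2}\,du\Big)^{1/2}\le\frac{C\sqrt t}{\rho_{h^+}(t)} .$$
Thus, with constants independent of $k$,
\begin{equation}\label{eq;tail}
|x(t)-\rho_{h^+}(t)\bs^+|\le C\sqrt t\qquad\text{for }C\le t\le t^+ .
\end{equation}
The bound on $y$ also bounds the action on bounded subintervals of the tail. An escaping past is treated in the same way.

\subsection{Passage to the limit}
Let $x_k$ be the projection of $z_k$. We have shown that the domains of the $z_k$ exhaust $\rr$ and that their actions are bounded on bounded intervals. By \eqref{eq;good} the points $z_k(u_0)$ stay in a compact set. Along a subsequence, $z_k$ converges locally uniformly to a lifted path $z$, and $x_k\rightharpoonup x$ in $H^1_{loc}$. We may also assume that each good time converges, and we denote its limit again by $u_n$.

By equicontinuity there is $\eta>0$ such that $|x_k|\le2R$ within time $\eta$ of the good time of train $0$, for all $k$. A modification on an interval shorter than $\eta$ therefore preserves \eqref{eq;norm}. So $z_k$ minimizes $\A$ with fixed endpoints on every such interval.

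Let $[a,b]$ be such an interval, with $a$ and $b$ not collision times of $x$. Such times are dense, since the action is finite. Any competitor $\tilde z$ for $z|_{[a,b]}$ can be adjusted near its ends to match $z_k$, with a change $o(1)$ of the action. Hence
$$\A(z;a,b)\le\liminf\A(z_k;a,b)\le\limsup\A(z_k;a,b)\le\A(\tilde z;a,b).$$
By Lemma \ref{lem;reg}, $x$ is a regularized solution. Taking $\tilde z=z$ shows that the actions converge. The kinetic and potential parts are separately lower semicontinuous, so $\dot x_k\to\dot x$ strongly in $L^2_{loc}$.

We now identify the future of $x$. The past is treated symmetrically.

\emph{Escaping case.} This follows from \eqref{eq;tail}.

\emph{Bounded case.} We have $|x(u_n)|\le R$ and $u_n\to\infty$, and $\mathcal B_n$ is bounded for $n\ge1$. By \eqref{eq;B} and Lemma \ref{lem;low}, $x$ is bounded for $t\ge0$.

\emph{Oscillatory case.} Again $|x(u_n)|\le R$. Now $\mathcal B_n=O(n^{1/3})$, while $u_{n+1}-u_{n-1}\ge n$ by \eqref{eq;K1}. As $U\ge m/(|x|+r_0)$, \eqref{eq;B} shows that $|x|+r_0\ge n^{2/3}/C$ somewhere on $[u_{n-1},u_{n+1}]$.

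\emph{Accelerating case.} For the path $z_k$, let $\nu(t)$ be the number of gates $j$ in the trains $1,\dots,k$ with $c(t)\in J_j^+$. By \eqref{eq;nest}, at least $\nu(t)-\nu(s)-1$ gates satisfy both $c(s)\in J_j^-$ and $c(t)\in J_j^+$. Each of them is split by an edge of $\E_s$, since $\Phi\ge1$, and these edges are distinct. So \eqref{eq;iota} gives
$$\nu(t)-\nu(s)\le C\big(1+\len(x_k;s,t)\big)\qquad\text{for }0\le t-s\le1 .$$
By the good gate of train $0$, $\nu$ vanishes at some time in $[-\Lambda,\Lambda]$. By the good gate of train $n$, it is at least $K_1+\dots+K_{n-1}$ at a later time not exceeding $S_{n+2}$. Sum over unit intervals and let $k\to\infty$, using the strong convergence. We get
$$K_1+\dots+K_{n-1}\le C\big(S_{n+2}+\Lambda+1+\len(x;-\Lambda,S_{n+2})\big).$$
Since $S_{i+1}-S_i\le2K_i\tau_i$ and $\tau_i\to0$, we have $S_n=o(K_1+\dots+K_{n-1})$. Since $S_n\ge n$ and $K_n=o(n)$, we have $S_{n+3}/S_n\to1$. It follows that $\len(x;0,t)/t\to\infty$. Also $|x(u_n)|\le R$, so $x$ is accelerating.

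This proves Theorem \ref{thm;final} and the existence part of Theorem \ref{thm;scatter}.

It remains to discuss collisions. By \eqref{eq;LC} below, a regularized solution which collides with $m_i$ is determined by the collision time, the value of $E$ at that time, and a vector $\zeta'$ with $|\zeta'|^2=m_i/2$. These data form a three-dimensional manifold. The data for which the solution has nonzero limiting velocities at both ends form an open subset. On it $(v^-,v^+)$ is a $C^1$ function, because the regularized flow is smooth and $|\nabla^2U|=O(|t|^{-3})$ along hyperbolic tails. So its image has measure zero in $\rr^4$, which completes the proof of Theorem \ref{thm;scatter}.

\section{Proof of Proposition \ref{prop;gate}}\label{sec;gate}

For a chord $g=\{a,b\}$ write $\iota_T(g)=\iota_T(a,b)$. Put
$$\kappa(T,u)=\max_{g\in\E_u}\iota_T(g),$$
which is finite because $\E_u$ has $N$ orbits. If $\iota_T(a,b)\le k$, then $a$ and $b$ are vertices of tiles at time $T$ which are at most $k$ steps apart. Hence
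\begin{equation}\label{eq;finite}
\text{the chords with }\iota_T\le k\text{ form finitely many orbits of }G .
\end{equation}

\subsection{Construction of the gate}
All choices in this subsection are made in the tessellation at time $T$. Its combinatorial structure does not depend on $T$, and so neither do the constants.

Consider two kinds of objects:
\begin{enumerate}
\item[(i)] chords $g$ with $\iota_T(g)\le N$;
\item[(ii)] ordered pairs $(\sigma,\sigma')$ of edges of $\E_T$ with no common end, which are the first and last of $N+1$ consecutive edges on a geodesic of the dual tree.
\end{enumerate}
They form a finite number $\lambda$ of orbits of $G$. To a representative of each orbit we attach a \emph{test pair} $(I,I')$ of arcs at time $T$, using (E4). In case (i), take $\overline I$ and $\overline{I'}$ in the two different components of $\partial\HH\setminus g$. Then $g$ splits $(I,I')$. In case (ii), the edges $\sigma$ and $\sigma'$ cut off two disjoint closed arcs. Take $\overline I$ and $\overline{I'}$ in the two different components of the complement of these arcs. Then every chord linked with both $\sigma$ and $\sigma'$ splits $(I,I')$.

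Label each edge by the ray under it. A non-backtracking path in the dual tree spells a word in which neighbouring letters differ. By (E2), two paths spelling the same word differ by an element of $G$. Each test pair determines such a word, spelled by the path from the edge of $I$ to the edge of $I'$, both included.

Start by crossing the edge of $J^-$ away from $J^-$, and then spell these $\lambda$ words one after another. Where necessary, insert one letter before a word to avoid backtracking. Let $J^+$ be the arc ahead of the last edge crossed. After replacing the representatives by suitable translates, we have
$$J^-\subset I,\qquad J^+\subset I'$$
for every test pair. This proves (a). It also shows that a chord which splits a test pair splits $(J^-,J^+)$.

Now let $g\in\E_u$ satisfy $\iota_T(g)=\kappa(T,u)=:k$. If $k\le N$, some translate of $g$ is a representative of kind (i), so it splits $(J^-,J^+)$.

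Suppose that $k>N$, and let $\sigma_1,\dots,\sigma_k$ be the edges of $\E_T$ linked with $g$, in their natural order. For $1\le p\le k-N$, the edges $\sigma_p$ and $\sigma_{p+N}$ have no common end. For if $c$ were one, the edges between them would end at $c$ as well. In the coordinates of (E3), the other ends of $\sigma_p$ and $\sigma_{p+N}$ would then be at distance $1$. The two ends of $g$ lie strictly on either side of these points, which contradicts (E3) for $\E_u$.

Hence some $\gamma_p\in G$ carries $(\sigma_p,\sigma_{p+N})$ to a representative of kind (ii). The edge $\gamma_pg\in\E_u$ then splits $(J^-,J^+)$. If $p$ and $p'$ give the same representative and the same edge, then $\gamma_p^{-1}\gamma_{p'}$ stabilizes $g$ and carries $\sigma_{p'}$ to $\sigma_p$. The stabilizer has order two, so each edge arises from at most $2\lambda$ values of $p$.

In all cases, the number of edges of $\E_u$ which split $(J^-,J^+)$ is at least
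$$\max\Big\{1,\ \frac{\kappa(T,u)-N}{2\lambda}\Big\}.$$
To obtain (b), it remains to show that a bound on $\kappa(T,u)$ implies a bound on $|u-T|$.

\subsection{Growth of $\kappa$}
We use the following theorem of Birman and Hilden \cite{BH73}; see also the discussion of Magnus' question in \cite{MW}. \emph{Artin's action of $B_N$ on the free group of rank $N$ induces a faithful action on its quotient $\zz_2*\dots*\zz_2$.}

It follows that the homomorphism $B_N/Z\to\operatorname{Out}(G)$ is injective. Indeed, suppose that a braid acts on $G$ as conjugation by $\gamma$. Every braid fixes $a_1\cdots a_N$, which generates the stabilizer of a cusp. So $\gamma$ commutes with this element, and is therefore a power of it. Conjugation by $a_1\cdots a_N$ is the action of a generator of $Z$. By faithfulness the braid lies in $Z$.

Take as a model the plane with the points $(1,0),\dots,(N,0)$ and the upward rays from them. Let $\E$ be the set of edges in its branched cover. Let $\phi_t$ be an orientation-preserving homeomorphism carrying the model points and rays to the primaries and rays at time $t$. A lift of $\phi_T^{-1}f_T$ identifies $\HH$ with the model cover. It carries $\E_T$ to $\E$, and $\E_u$ to $b(\E)$, where $b$ is a lift of
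$$\phi_T^{-1}f_Tf_u^{-1}\phi_u .$$
The mapping class of this homeomorphism is the element of $B_N/Z$ given by the braid $\beta$ of the primaries between the times $T$ and $u$, or its inverse.

Suppose that $\kappa(T,u)\le k$. By \eqref{eq;finite} there are only finitely many possibilities, independent of $T$ and $u$, for $b(\E)$ as a set of chords. This set determines its tiles as ideal polygons, and it determines the half-turns preserving their sides. So it determines the set $\{ba_1b^{-1},\dots,ba_Nb^{-1}\}$ up to simultaneous conjugation in $G$. Thus the outer automorphism induced by $b$ lies in a finite set depending only on $k$. By injectivity, so does the braid. Definition \ref{dfn;braiding} now bounds $|u-T|$, and the proposition is proved.

\section{Proof of Lemma \ref{lem;reg}}\label{sec;reg}

Away from collisions $\pi_t$ is a local homeomorphism. So all small variations of $x$ lift, and $x$ solves \eqref{eq;R} there.

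Suppose that $x$ collides with $m_i=\mu$ at a time which we take to be $0$. Identify $\rr^2$ with $\mathbb C$ and put $\xi=x-q_i$. Since $f_t$ is a translation on the $\dl$-disc, there is a coordinate $\zeta$ on $\HH$ near $z(0)$, independent of time, in which $\xi=\zeta^2$. Integrating by parts, we see that near $t=0$ the path $\zeta$ is a fixed-end minimizer of
$$\mathcal J=\int\tfrac12|\dot\xi|^2+\frac\mu{|\xi|}+W(\xi,t)\,dt,\qquad
W=\sum_{l\ne i}\frac{m_l}{|\xi+q_i-q_l|}-\langle\ddot q_i,\xi\rangle .$$
The function $W$ is smooth near $(0,0)$. Put $E=\frac12|\dot\xi|^2-\mu/|\xi|$, which is integrable.

Following \cite{Yu}, we vary the time in the relative path. Let $\theta_\ep(t)=t+\ep\psi(t)$, with $\psi$ smooth and supported near $0$. The path $\zeta\circ\theta_\ep^{-1}$ is an admissible competitor, and on it $\mathcal J$ equals
$$\int\frac{|\dot\xi|^2}{2\dot\theta_\ep}+\Big(\frac\mu{|\xi|}+W(\xi,\theta_\ep)\Big)\dot\theta_\ep\,dt .$$
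Differentiating at $\ep=0$ gives $\frac d{dt}(E-W)=-\partial_tW$ in the sense of distributions. So $E$ agrees almost everywhere with a continuous function, which we again call $E$.

At the times near $0$ which are not collision times,
$$\frac{d^2}{dt^2}|\xi|^2=\frac{2\mu}{|\xi|}+4E+2\langle\xi,\nabla W\rangle>0 .$$
So no collision-free interval near $0$ has collisions at both ends. The collision times form a closed set of measure zero, and hence $0$ is isolated in it.

Since the action is finite, $\sigma=\int_0^tdt/|\xi|$ is finite. Let a prime denote $d/d\sigma$. On each side of $\sigma=0$, equation \eqref{eq;R} becomes Levi-Civita's system
\begin{equation}\label{eq;LC}
\zeta''=\tfrac12E\zeta+\tfrac12|\zeta|^2\bar\zeta\,\nabla W,\qquad
E'=2\langle\nabla W,\zeta\zeta'\rangle,\qquad t'=|\zeta|^2,
\end{equation}
with $2|\zeta'|^2=\mu+E|\zeta|^2$. As $\zeta''=O(|\zeta|)$, the one-sided limits $b^\pm=\zeta'(0^\pm)$ exist. They satisfy $|b^\pm|=\sqrt{\mu/2}$, and $\zeta(\sigma)=b^\pm\sigma+O(|\sigma|^3)$ for $\pm\sigma>0$. The system \eqref{eq;LC} is smooth at $\zeta=0$, and $E$ is continuous. So it is enough to prove that $b^+=b^-$.

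For any path parametrized so that $dt=|\zeta|^2d\sigma$, we have
$$\Big(\tfrac12|\dot\xi|^2+\frac\mu{|\xi|}\Big)dt=\big(2|\zeta'|^2+\mu\big)\,d\sigma .$$
The piece $|\sigma|\le\ep$ of our path takes time $O(\ep^3)$ and contributes $4\mu\ep+O(\ep^3)$ to $\mathcal J$. Replace it by the straight segment from $\zeta(-\ep)$ to $\zeta(\ep)$, traversed with $|\zeta'|=\sqrt{\mu/2}$. This segment also takes time $O(\ep^3)$, and it contributes
$$4\mu\ep\,\frac{|b^++b^-|}{|b^+|+|b^-|}+O(\ep^3).$$
Restore the final time by rescaling time linearly on the remaining part of the interval. The scaling factor is $1+O(\ep^3)$, so this changes $\mathcal J$ by $O(\ep^3)$. If $b^+\ne b^-$, the fraction above is smaller than $1$, and for small $\ep$ we have decreased $\mathcal J$. This is impossible. Hence $b^+=b^-$, and $x$ is a regularized solution.

\end{document}
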